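\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, fullpage}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\newtheorem{Claim}{Claim}
\newtheorem{Def}{Definition}
\newtheorem{Fact}{Fact}
\newenvironment{proof}{\noindent {\textbf{Proof }}}{$\Box$ \medskip}

\newcommand{\defeq}{\stackrel{\mathsf{def}}{=}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{{\mathsf{R}}}
\newcommand{\LV}{{\mathsf{LV}}}
\newcommand{\prt}{{\mathsf{prt}}}
\newcommand{\maj}{{\mathsf{Maj}}}
\newcommand{\tribes}{{\mathsf{Tribes}}}

\begin{document}
\title{Randomized Query-to-Communication Lifting with Gadgets of Constant Size for Three or More Players}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that randomized query complexity lifts to randomized communication complexity through a gadget of {\em constant size}, as soon as there are three players (number in hand, with a shared blackboard). The result holds for every relation and any number of rounds, and the bounds do not depend on the number of variables. Let $q$ be the randomized query complexity. For $k\geq 4$ players, each holding three bits per variable, the lifted problem needs $\Omega(k\cdot q^{1-6/(k+3)})$ bits of communication. This matches the trivial upper bound $O(kq)$ once $k\geq\log q$. For three players we obtain the bound $\Omega(q^{1/13})$. The same results hold for Las Vegas protocols. The case of two players remains open.
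\end{abstract}

\section{Introduction}

Jain and Klauck~\cite{JK10} looked for a general method to prove lower bounds on randomized complexity, and defined one linear program, the partition bound, for both decision trees and communication protocols. Lower bounds are far easier to obtain for decision trees, so one would like to prove them there and carry them over. Their question about the communication partition bound of $\tribes$, later answered by Harsha and Jain~\cite{HJ13}, is of this kind: each variable of a query problem is replaced by a fixed small function of the players' inputs, called a {\em gadget}. The partition bound can be almost quadratically smaller than randomized query complexity~\cite{AKK16}, so the real goal is to carry over the query complexity itself. We do this, with a gadget of constant size, for every number of players except two.

\subsection{Two Players}

Theorems that transfer query lower bounds to communication are called {\em lifting theorems}, and go back to Raz and McKenzie~\cite{RM99}. G\"o\"os, Pitassi and Watson~\cite{GPW20} proved one for randomized complexity, with an index gadget of size polynomial in the number $n$ of variables. Chattopadhyay et al.~\cite{CFKMP21} proved one for the inner product on $\Theta(\log n)$ bits. Whether a gadget of constant size can suffice is a well-known question~\cite{GLMWZ16,BK23}. Beame and Koroth~\cite{BK23} showed that the entropy invariants on which these proofs rest are insufficient below logarithmic size.

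With constant-size gadgets one can lift measures that are weaker than randomized query complexity: approximate degree~\cite{She11}, critical block sensitivity~\cite{HN12,GP18} and the classical adversary bound~\cite{ABK21}. There are also results for specially structured outer functions, such as~\cite{Pab26}. Randomized query complexity itself has been lifted with such gadgets to parity decision trees, and to protocols in which one player may send only parities~\cite{PS25,BI25}.

\subsection{Three or More Players}

We consider $k$ players, each seeing only her own input, who write arbitrary messages on a blackboard. The closest earlier result that we know is by Hosseini, Lovett and Yaroslavtsev~\cite{HLY19}. They turn one-way protocols for $f(x^1+\cdots+x^k)$ into linear sketches, when $k$ is of the order of $n$. As far as we know, randomized query complexity has not previously been lifted for all relations, with a constant-size gadget and unrestricted messages, for any fixed number of players, even with a polynomial loss.

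We prove such a theorem for every $k\geq 3$ (Theorem~\ref{thm:main}). For $k\geq4$ each player holds three bits per variable, and the gadget is the majority of the bitwise XOR of these triples. The exponent in our bound tends to $1$ as $k$ grows. We prove more than a lower bound: a decision tree can approximately sample the entire transcript of any protocol (Theorem~\ref{thm:sim}). We fall short of the ideal statement in two respects. Two players are not covered, and for fixed $k$ the exponent is below $1$.

The proof has three ingredients.

First, earlier simulations keep the probability of every output of the gadgets close to uniform from both sides. We only keep it from being too small, and only on average over the run of the simulation. This suffices because transcript probabilities sum to one, as in Patarin's H-coefficient technique~\cite{Pat08}.

Second, such a one-sided bound follows from Shannon entropy alone. If the sum of the inputs in each half of the players is statistically close to uniform, then the total sum takes {\em every} value with at least almost its uniform probability. Entropy defects of independent bits multiply under addition, a phenomenon familiar from~\cite{WZ73}. So it is enough to query the few variables where the defect is noticeable. Three players cannot be split into two such halves. For them we build a coupling one coordinate at a time and control it by hypercontractivity.

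Third, each query is paid for by a drop in the total defect. Here we use that a majority of three can be fixed while any one argument stays free. This is the {\em stifling} property of Chattopadhyay, Mande, Sanyal and Sherif~\cite{CMSS23}, used in randomized form in~\cite{PS25,BI25}. Charging queries to an entropy defect is standard since~\cite{RM99,GPW20}.

\section{The Lifting Theorem}

We first fix the gadgets and the models, and then compare the two complexities. One lemma is postponed to Section~\ref{sec:coupling}.

\subsection{Definitions}

Throughout, $f\subseteq\{0,1\}^n\times\mathcal Z$ is a relation in which every input has a valid output. A partial function is the relation that allows every output outside its domain. Entropy $H$ is measured in nats, and $\log$ is to base $2$. A {\em density} on a finite set is a nonnegative function with mean $1$ under the uniform distribution. On an additive group, $(\alpha*\beta)(x)\defeq\E_y[\alpha(y)\beta(x-y)]$ with $y$ uniform.

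\subsubsection{New Definitions}

\begin{Def}[Gadget]
For $k\geq4$ let $G=\F_2$ and $h(w)=w$. For $k=3$ let $G=\F_2^{14}$ and $h(w)=w_1w_2+w_3w_4+\cdots+w_{13}w_{14}$. For $x^1,\ldots,x^k\in G^3$ define
\[ g_k(x^1,\ldots,x^k)\defeq\maj\Big(h\big(\textstyle\sum_j x^j_1\big),\,h\big(\sum_j x^j_2\big),\,h\big(\sum_j x^j_3\big)\Big)\enspace. \]
In the problem $f\circ g_k$, player $j$ holds $x^j\in G^{[n]\times[3]}$. The players must solve $f$ on the string $z$ with $z_i=g_k(x^1_i,\ldots,x^k_i)$. We call $(i,1),(i,2),(i,3)$ the {\em cells} of the variable $i$, and we order all cells lexicographically.
\end{Def}

\begin{Def}[Hard distribution]
For $t\in\{0,1\}$ let $\omega_t$ be the density of the uniform distribution on $h^{-1}(t)\subseteq G$. For $z\in\{0,1\}^n$ and $\ell\in[3]^n$, let $\mu_{z,\ell}$ be the distribution on inputs with density
\[ \prod_{i\in[n]}\ \prod_{a\neq\ell_i}\omega_{z_i}\Big(\sum_j x^j_{i,a}\Big)\enspace. \]
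We call $(i,\ell_i)$ the {\em spare} cell of $i$. Let $\mu_z$ be the average of $\mu_{z,\ell}$ over uniform $\ell$.
\end{Def}

On the support of $\mu_z$, at least two cells of each variable $i$ evaluate to $z_i$. Hence the gadgets output $z$.

\begin{Def}[Defect and penalty]
Let $Y$ have distribution $P$ on $G^N$. The {\em defect} of $P$ at position $s$ is $d_s(P)\defeq\ln|G|-H(Y_s\mid Y_{<s})\geq0$. The {\em penalty} of a vector $u\in\mathbb R_{\geq0}^k$ is
\[
\psi(u)\defeq\prod_{j\leq k/2}(2u_j)+\prod_{j>k/2}(2u_j)\quad(k\geq4\text{ even}),\qquad
\psi(u)\defeq C\sum_{i\neq j}u_i^{3/4}u_j^{1/2}\quad(k=3)\enspace.
\]
The last sum is over ordered pairs, and $C$ is an absolute constant chosen in Section~\ref{sec:three}.
\end{Def}

In both cases $\psi$ is nondecreasing and concave in each argument separately.

\subsubsection{Known Definitions and Facts}

\begin{Def}[Protocols]
A deterministic $k$-player protocol is a binary tree. At each internal node a designated player announces a bit that depends only on her own input, and this bit selects a child. Leaves are labeled with outputs, and the cost is the depth. A randomized protocol is a distribution over deterministic ones. We write $\R^k_\epsilon(\cdot)$ for the least cost of a randomized protocol with worst-case error $\epsilon$, and $\R_\epsilon(f)$ for the $\epsilon$-error randomized query complexity of $f$.
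\end{Def}

\begin{Fact}\label{fact:pinsker}
If $Y$ has density $\alpha$ on a set $S$, then $\E|\alpha-1|\leq\sqrt{2(\ln|S|-H(Y))}$ (Pinsker's inequality). If $Y$ is a bit with bias $\beta=\E(-1)^Y$, then $\beta^2/2\leq\ln2-H(Y)\leq\beta^2$.
\end{Fact}

\begin{Fact}[Riesz--Thorin]\label{fact:rt}
Let $M$ be a linear operator between the function spaces of two finite probability spaces. Then $\|M\|_{4/3\to4}\leq\sqrt{\|M\|_{1\to\infty}\,\|M\|_{2\to2}}$.
\end{Fact}

\begin{Fact}[\cite{RX16}]\label{fact:rx}
Let $U$ be a real function on a finite probability space and let $1<p\leq2$. Then $\|U\|_p^2\geq(\E U)^2+(p-1)\|U-\E U\|_p^2$.
\end{Fact}

\subsection{Comparison between query and communication complexity}

Our main result is the following.

\begin{Thm}\label{thm:main}
Let $f$ be a relation, let $\epsilon\geq0$ and $\delta\in(0,1)$, and put $q\defeq\R_{\epsilon+\delta}(f)$. The constants below depend only on $\delta$.
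\begin{enumerate}
\item For $k\geq3$, \ $\R^k_\epsilon(f\circ g_k)=O(k\cdot\R_\epsilon(f))$.
\item $\R^3_\epsilon(f\circ g_3)=\Omega(q^{1/13})$.
\item For $k\geq4$, \ $\R^k_\epsilon(f\circ g_k)=\Omega(k\cdot q^{1-6/(k+3)})$.
\item For $k\geq4$ with $2^k\geq q$, \ $\R^k_\epsilon(f\circ g_k)=\Omega(kq)$.
\end{enumerate}
\end{Thm}

For partial functions the error can be reduced by repetition, so Parts 1 and 4 give $\R^k_{1/3}(f\circ g_k)=\Theta(k\cdot\R_{1/3}(f))$ whenever $k\geq\max\{4,\log\R_{1/3}(f)\}$. We derive Theorem~\ref{thm:main} from the next statement, which is proved in Section~\ref{sec:sim}.

\begin{Thm}\label{thm:sim}
Let $k=3$, or let $k\geq4$ be even. Consider a deterministic $k$-player protocol of cost at most $c$, where $c\geq1$, and let $\delta\in(0,1)$. There is a randomized decision tree that outputs a leaf of the protocol or the symbol $\bot$, such that the following hold for every $z\in\{0,1\}^n$.
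\begin{enumerate}
\item The output is within statistical distance $\delta$ of the leaf reached by an input drawn from $\mu_z$.
\item A leaf that has probability zero under $\mu_z$ is never output.
\item The expected number of queries is at most $\frac{12c}{k}\,(c^3/\delta^2)^{2/(k-2)}$ for even $k$, and $O(c^{13}/\delta^8)$ for $k=3$.
\end{enumerate}
\end{Thm}

\begin{proof}{\bf of Theorem~\ref{thm:main}.}
\begin{enumerate}
\item The players run an optimal decision tree with public coins. To answer a query to $z_i$, each of them announces her three cells of the variable $i$.

\item Take an $\epsilon$-error protocol of cost $c$. If $c=0$ then $q=0$, so assume $c\geq1$. Draw the public coins, apply Theorem~\ref{thm:sim} with parameter $\delta/2$, and output the label of the sampled leaf. On every $z$ the error is at most $\epsilon+\delta/2$. Halt if the number of queries would exceed $2/\delta$ times the bound on its expectation. By Markov's inequality this adds at most $\delta/2$ to the error. For $k=3$ we get $q=O(c^{13})$.

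\item For even $k$ the same algorithm gives
\[ q\leq\frac2\delta\cdot\frac{12c}k\Big(\frac{4c^3}{\delta^2}\Big)^{2/(k-2)}\leq\frac{6144}{\delta^3}\Big(\frac ck\Big)^{(k+4)/(k-2)}\enspace, \]
where we used $k^{6/(k-2)}\leq64$. Hence $c=\Omega(k\cdot q^{1-6/(k+4)})$. For odd $k\geq5$, fix the input of the last player to zero. This yields a protocol for $f\circ g_{k-1}$, to which the even case applies.

\item If $2^k\geq q$ then $q^{6/(k+3)}\leq64$, and the claim follows from Part 3.
\end{enumerate}
\end{proof}

\subsection{The simulation}\label{sec:sim}

The decision tree pretends that the players' inputs are independent. Whenever it queries some variables, it has to fix their cells consistently with the answers. The next lemma does this while disturbing the players' distributions very little. Its proof is given in Section~\ref{sec:coupling}.

\begin{Lem}[Coupling]\label{lem:coupling}
Let $k=3$, or let $k\geq4$ be even. Let $P_1,\ldots,P_k$ be distributions on $G^N$ and let $t\in\{0,1\}^N$. There is a nonnegative function $\kappa$ on tuples $y=(y^1,\ldots,y^k)\in(G^N)^k$ with the following properties.
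\begin{enumerate}
\item[(a)] $\kappa(y)\leq\prod_jP_j(y^j)\cdot\prod_s\omega_{t_s}\big(\sum_jy^j_s\big)$ for all $y$.
\item[(b)] For each $j$, the marginal of $\kappa$ on $y^j$ is at most $P_j$ pointwise.
\item[(c)] For all functions $U_1,\ldots,U_k\geq0$ on $G^N$,
\[ \sum_y\kappa(y)\,\psi\big(U_1(y^1),\ldots,U_k(y^k)\big)\leq\psi\big(\E_{P_1}U_1,\ldots,\E_{P_k}U_k\big)\enspace. \]
\item[(d)] $\sum_y\kappa(y)\geq1-\sqrt{\sum_s\psi\big(d_s(P_1),\ldots,d_s(P_k)\big)}$.
\end{enumerate}
\end{Lem}

\begin{proof}{\bf of Theorem~\ref{thm:sim}.}
By padding with constant bits we may assume that all leaves have depth $c$. Put $\eta\defeq\delta^2/c^3$. Let $\theta\defeq\frac k4\,\eta^{2/(k-2)}$ for even $k$, and $\theta\defeq(\eta/(6C))^4$ for $k=3$. Then
\begin{equation}\label{eq:small}
\|u\|_1\leq\theta\quad\Rightarrow\quad\psi(u)\leq\eta\,\|u\|_1\enspace.
\end{equation}
Indeed, for even $k$ the AM--GM inequality gives $\psi(u)\leq(4\|u\|_1/k)^{k/2}\leq(4\theta/k)^{k/2-1}\|u\|_1$. For $k=3$ we have $\psi(u)\leq6C\|u\|_1^{5/4}$.

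\medskip\noindent{\em States.}
A state consists of a node $v$ of the protocol, the set $F\subseteq[n]$ of variables not yet queried, and a nonempty set $A_j$ of inputs for each player $j$. All inputs in $A_1\times\cdots\times A_k$ will reach $v$. Initially $v$ is the root, $F=[n]$, and $A_j$ contains all inputs of player $j$.

Given a state, let $X^j$ be uniform on $A_j$. For a cell $s\in F\times[3]$ define
\[ d_{s,j}\defeq\ln|G|-H\big(X^j_s\mid X^j_{s'}:s'\in F\times[3],\ s'<s\big)\enspace, \]
and put
\[ D\defeq\sum_{s,j}d_{s,j}\enspace,\qquad\Psi\defeq\sum_s\psi(d_{s,1},\ldots,d_{s,k})\enspace. \]

\medskip\noindent{\em One round.}
If player $j$ speaks at $v$, let $M^j$ be the bit she sends on input $X^j$. For the other players let $M^j$ be constant. Consider a set $J\subseteq F$ for which the spare cells $(i,\ell_i)$, $i\in J$, have been chosen. Let $Y^j$ be the restriction of $X^j$ to the non-spare cells of the variables in $J$. For $s\in(F-J)\times[3]$ define
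\[ \bar d_{s,j}\defeq\ln|G|-H\big(X^j_s\mid Y^j,\ M^j,\ (X^j_{s'}:s'\in(F-J)\times[3],\ s'<s)\big)\enspace,\qquad\bar D\defeq\sum_{s,j}\bar d_{s,j}\enspace. \]
These numbers are recomputed whenever $J$ changes. A round has three steps.
\begin{enumerate}
\item Start with $J=\emptyset$. While some cell $s$ has $\sum_j\bar d_{s,j}>\theta$, take the first such cell and let $i$ be its variable. Query $z_i$, draw $\ell_i\in[3]$ uniformly, and add $i$ to $J$.
\item Apply Lemma~\ref{lem:coupling} to the distributions of $Y^1,\ldots,Y^k$, with $t_{(i,a)}=z_i$. Choose $y$ with probability $\kappa(y)$. With the remaining probability, which is nonnegative by (b), output $\bot$ and halt.
\item For each $j$, draw $m^j$ from the distribution of $M^j$ given $Y^j=y^j$. This is well defined by (a). Replace $A_j$ by its subset on which $Y^j=y^j$ and $M^j=m^j$. Replace $F$ by $F-J$, and move to the child of $v$ selected by the speaker's bit.
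\end{enumerate}
After $c$ rounds the tree outputs the current leaf if $\Psi<1$, and $\bot$ otherwise.

Fix $z$. Let $D_r$ and $\Psi_r$ be the values of $D$ and $\Psi$ after $r$ rounds, both taken to be $0$ if the tree has halted in Step 2. Note that $D_0=\Psi_0=0$.

\begin{Claim}\label{cl:step}
From any state, the values at the end of Step 1 satisfy $\E[\bar D+\theta|J|/3]\leq D+1$.
\end{Claim}
\begin{proof}
By the chain rule, player $j$ contributes to $\bar D$ the amount
\[ 3|F-J|\ln|G|-H\big(X^j_{(F-J)\times[3]}\mid Y^j,M^j\big)\enspace. \]
Only one bit is sent, so $\bar D\leq D+\ln2$ when $J=\emptyset$.

Now suppose that the cell $s$ causes $i$ to be added to $J$. Fix a player $j$. Let $V=(Y^j,M^j)$ before the addition. Let $S$ be her spare cell of $i$, let $T$ be her other two cells of $i$, and let $W$ be her cells of the other variables in $F-J$. Her contribution drops by
\begin{align*}
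3\ln|G|-H(S,T,W\mid V)+H(W\mid T,V)
&=\big(2\ln|G|-H(T\mid V)\big)+\big(\ln|G|-H(S\mid T,W,V)\big)\enspace.
\end{align*}
Both terms are nonnegative. If the spare cell is $s$, then the second term is at least $\bar d_{s,j}$, since it conditions on more. This happens with probability $1/3$, and then $\bar D$ drops by more than $\theta$. Thus $\bar D+\theta|J|/3$ is a supermartingale during the loop, which has at most $n$ iterations.
\end{proof}

\begin{Claim}\label{cl:pot}
The expected number of queries is at most $3c/\theta$, and $\E\Psi_r\leq\eta c$ for all $r\leq c$.
\end{Claim}
\begin{proof}
Condition on everything up to the end of Step 1 of round $r$. In the next state, $d_{s,j}$ is a nonnegative function of $(y^j,m^j)$. Its mean under the distribution of $(Y^j,M^j)$ is $\bar d_{s,j}$. By (b) we therefore have $\E D_r\leq\bar D$. To bound $\Psi_r$, first average over the speaker's bit, using that $\psi$ is concave in her argument, and then apply (c). Since the loop has ended, (\ref{eq:small}) gives
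\[ \E\Psi_r\leq\sum_s\psi(\bar d_{s,1},\ldots,\bar d_{s,k})\leq\eta\bar D\enspace. \]
Now remove the conditioning, and let $q_r$ be the number of queries in the first $r$ rounds. Write $\bar D_r$ for the value of $\bar D$ at the end of Step 1 of round $r$, or $0$ if that round is not reached. Claim~\ref{cl:step} and induction give $\E\bar D_r+\theta\,\E q_r/3\leq r$. Both statements follow.
\end{proof}

Substituting the value of $\theta$ gives Part 3 of the theorem.

For the analysis only, we extend each run that outputs a leaf by one imaginary round. In this round we set $J=F$, draw the remaining $\ell_i$, perform Step 2, and restrict each $A_j$ to $Y^j=y^j$. Call the extended run {\em successful} if $\bot$ occurs neither in the real run nor in the imaginary round.

\begin{Claim}\label{cl:succ}
The extended run is successful with probability at least $1-\delta$.
\end{Claim}
\begin{proof}
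In Step 2, the defect of the distribution of $Y^j$ at a cell $s$ is at most $d_{s,j}$, because it conditions on fewer cells. By (d) and the monotonicity of $\psi$, Step 2 outputs $\bot$ with probability at most $\sqrt\Psi$, where $\Psi$ belongs to the state at the start of the round. The bound $\sqrt{\Psi_c}$ covers the final test and the imaginary round together, since the test fails only when $\Psi_c\geq1$. So the probability of failure is at most
\[ \sum_{r=0}^c\E\sqrt{\Psi_r}\leq c\sqrt{\eta c}=\delta\enspace. \]
\end{proof}

For a leaf $v$, let $\sigma(v)$ be the probability that the extended run is successful and ends at $v$. Let $\mu_z(v)$ be the probability that an input drawn from $\mu_z$ reaches $v$.

\begin{Claim}\label{cl:dom}
For every leaf $v$, \ $\sigma(v)\leq\mu_z(v)$.
\end{Claim}
\begin{proof}
We may draw all of $\ell$ in advance, so fix it. Then $J$ is determined by the state, and a successful run is determined by the outcomes of Steps 2 and 3. Two different runs end in disjoint boxes $A_1\times\cdots\times A_k$, as one sees from the first round in which they differ.

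By (a), a round moves from the sets $A_j$ to the sets $A'_j$ with probability at most
\[ \prod_j\frac{|A'_j|}{|A_j|}\cdot\prod_{i\in J}\ \prod_{a\neq\ell_i}\omega_{z_i}\Big(\sum_jy^j_{i,a}\Big)\enspace. \]
Multiply these bounds along a successful run that ends in the box $B$. The ratios telescope to the uniform measure of $B$. Each non-spare cell is fixed in exactly one round, so the other factors multiply to the density of $\mu_{z,\ell}$, which is constant on $B$. Hence the run has probability at most $\mu_{z,\ell}(B)$. All inputs in $B$ reach the leaf of the run. Summing over the runs that end at $v$ and averaging over $\ell$ proves the claim.
\end{proof}

The function $\sigma$ lies below both $\mu_z$ and the output distribution of the tree, and its total mass is at least $1-\delta$. This gives Part 1. If the tree outputs $v$, then $\Psi<1$, so by (d) the imaginary round succeeds with positive probability. Hence $\mu_z(v)\geq\sigma(v)>0$, which is Part 2.
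\end{proof}

\subsection{Las Vegas complexity}

A Las Vegas algorithm or protocol never gives a wrong answer, and on each input it gives up with probability at most $1/2$. Write $\LV(f)$ and $\LV^k(\cdot)$ for the corresponding query and communication complexities.

\begin{Cor}
For every relation $f$, \ $\LV^3(f\circ g_3)=\Omega(\LV(f)^{1/13})$, and $\LV^k(f\circ g_k)=\Omega(k\cdot\LV(f)^{1-6/(k+3)})$ for $k\geq4$.
\end{Cor}
\begin{proof}
Use the algorithm from the proof of Theorem~\ref{thm:main} with $\delta=1/5$. Let it give up when it sees $\bot$ or runs out of queries. By Part 2 of Theorem~\ref{thm:sim}, every sampled leaf is reached by an input on which the gadgets output $z$. So no answer is wrong. One run gives up with probability at most $0.7$, and two independent runs both do so with probability less than $1/2$.
\end{proof}

\subsection{Example: Streaming}

Consider a vector in $\F_2^{[n]\times[3]}$ that starts at zero and receives a stream of bit flips. The task is to solve $f$ on the $n$ majorities of the final vector. The algorithm may read its random bits for free.

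\begin{Cor}
Let $k\geq4$ and fix $\delta\in(0,1)$. If an algorithm with $p$ passes and $m$ bits of memory has error $\epsilon$ on all streams of at most $3kn$ flips, then $pm=\Omega(\R_{\epsilon+\delta}(f)^{1-6/(k+3)})$.
\end{Cor}
\begin{proof}
Player $j$ supplies the flips in the support of $x^j$ and then announces the contents of the memory. This solves $f\circ g_k$ with $kpm$ bits, so Theorem~\ref{thm:main} applies.
\end{proof}

Streams of length $O(n)$ thus give every exponent below $1$, and streams of length $O(n\log n)$ give $pm=\Omega(\R_{\epsilon+\delta}(f))$.

\subsection{Separations between bounds}

Let $\prt^k_\epsilon$ be the partition bound of~\cite{JK10} with rectangles replaced by boxes $A_1\times\cdots\times A_k$. For a total function it is at most the number of boxes in any partition into monochromatic boxes. The lower bounds of Theorem~\ref{thm:main} cannot in general be obtained from this program.

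\begin{Cor}
For every $\gamma>0$ there are a constant $k$ and total Boolean functions $f$, of unbounded query complexity, with $\R^k_{1/3}(f\circ g_k)\geq(\log\prt^k_0(f\circ g_k))^{2-\gamma}$.
\end{Cor}
\begin{proof}
By~\cite{AKK16} there are total functions $f$ with $\R_{1/3}(f)\geq u^{2-o(1)}$, as $u\to\infty$, whose domain is partitioned into monochromatic subcubes of codimension at most $u$. There are at most $2^u$ such subcubes. For $k\geq4$ the preimage of each splits into at most $2^{3ku}$ boxes. Hence $\log\prt^k_0(f\circ g_k)\leq(3k+1)u$. Now apply Theorem~\ref{thm:main} with a sufficiently large $k$, and reduce the error by repetition.
\end{proof}

\section{Couplings}\label{sec:coupling}

It remains to prove Lemma~\ref{lem:coupling}. We begin with the easier case.

\subsection{An even number of players}

\begin{proof}{\bf of Lemma~\ref{lem:coupling} for even $k$.}
Here $G=\F_2$, and the product $\prod_s\omega_{t_s}(w_s)$ equals $2^N$ if $w=t$ and $0$ otherwise. Let $Y^j\sim P_j$ be independent. Let $\lambda$ be the density of $L\defeq\sum_{j\leq k/2}Y^j$, and let $\rho$ be the density of $t+\sum_{j>k/2}Y^j$. For a tuple $y$ write $w=\sum_{j\leq k/2}y^j$, and define
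\[ \kappa(y)\defeq\prod_jP_j(y^j)\cdot\frac{2^N\cdot\mathbf 1[\sum_jy^j=t]}{\max\{1,\lambda(w)\}\cdot\max\{1,\rho(w)\}}\enspace. \]
Property (a) is immediate. Summing over the second half of the players gives
\[ \prod_{j\leq k/2}P_j(y^j)\cdot\frac{\rho(w)}{\max\{1,\lambda(w)\}\cdot\max\{1,\rho(w)\}}\leq\prod_{j\leq k/2}P_j(y^j)\enspace, \]
and the symmetric statement holds for the other half. This gives (b). It also gives (c), since each of the two terms of $\psi$ is a product over one half.

For (d), let $w$ be uniform and write $a_+=\max\{a,0\}$. Then
\begin{equation}\label{eq:mass}
\sum_y\kappa(y)=\E\big[\min\{1,\lambda(w)\}\min\{1,\rho(w)\}\big]\geq1-\E(1-\lambda)_+-\E(1-\rho)_+\enspace.
\end{equation}
Let $\beta_{s,j}$ be the bias of $Y^j_s$ given $Y^j_{<s}$. Given the prefixes of all players in the first half, $L_s$ has bias $\prod_{j\leq k/2}\beta_{s,j}$. These prefixes determine $L_{<s}$, and they are independent. So Fact~\ref{fact:pinsker} gives
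\[ \Delta\defeq N\ln2-H(L)\leq\sum_s\E\prod_{j\leq k/2}\beta_{s,j}^2=\sum_s\prod_{j\leq k/2}\E\beta_{s,j}^2\leq\sum_s\prod_{j\leq k/2}2d_s(P_j)\enspace. \]
The same holds for the corresponding quantity $\Delta'$ of the second half. Since $\E(1-\lambda)_+=\frac12\E|\lambda-1|$, Pinsker's inequality bounds the loss in (\ref{eq:mass}) by $\sqrt{\Delta/2}+\sqrt{\Delta'/2}\leq\sqrt{\Delta+\Delta'}$.
\end{proof}

\subsection{Three players}\label{sec:three}

Now $G=\F_2^{14}$. Every Fourier coefficient of $(-1)^h$ is $\pm2^{-7}$, and
\[ \omega_t=\frac{1+(-1)^{t+h}}{1+(-1)^t2^{-7}}\enspace. \]
Hence $0\leq\omega_t\leq3$, and every nontrivial Fourier coefficient of $\omega_t$ is at most $1/127$ in absolute value. The constants in $O(\cdot)$ below are absolute, and may involve $|G|$.

We first treat a single cell. The point is that the loss is of third order in the deviations of the players, and vanishes if only one of them deviates.

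\begin{Lem}\label{lem:cell}
Let $\omega\in\{\omega_0,\omega_1\}$ and let $\alpha_1,\alpha_2,\alpha_3$ be densities on $G$. Put
\[ a_j\defeq\|\alpha_j-1\|_\infty\enspace,\qquad\tau\defeq\sum_{i\neq j}a_i^2a_j\enspace,\qquad W(x)\defeq\alpha_1(x_1)\alpha_2(x_2)\alpha_3(x_3)\,\omega(x_1+x_2+x_3)\enspace. \]
There are real functions $\pi\geq0$ and $\xi$ on $G^3$ with the following properties, where $x\in G^3$ is uniform.
\begin{enumerate}
\item $\pi\leq e^{-\xi}W$.
\item $\E[\pi\mid x_j]\leq\alpha_j(x_j)$ for each $j$, and $\E\pi\geq1-O(\tau)$.
\item $|\E[\pi\xi]|=O(\tau)$ and $\E[\pi\xi^2]=O(\tau)$.
\item For $i\neq j$ and all $U,V\geq0$ on $G$, \ $\E[\pi\,U(x_i)V(x_j)]\leq\|U\|_{L_{4/3}(\alpha_i)}\|V\|_{L_{4/3}(\alpha_j)}$.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $C_0$ be a sufficiently large constant. If $C_0\tau\geq1$, take $\pi=\xi=0$. From now on assume $\tau<1/C_0$. Let $\beta_j\defeq\alpha_j-1$, define
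\[ e_1\defeq\omega*\alpha_2*\alpha_3-1=\omega*\beta_2*\beta_3\enspace, \]
and define $e_2,e_3$ symmetrically. We set
\[ \xi(x)\defeq e_1(x_1)+e_2(x_2)+e_3(x_3)\enspace,\qquad\pi\defeq(1-C_0\tau)(1-\xi)W\enspace. \]
We have $|e_1|\leq a_2a_3$ and $a_3\leq|G|$, so $e_1^2\leq|G|\tau$. Thus $|e_j|$ and $|\xi|$ are $O(\sqrt\tau)$. In particular they are at most $1$, and $\pi\geq0$. Since $\E e_j=0$, we also have
\begin{equation}\label{eq:triple}
|\E[\alpha_je_j]|=|\E[\beta_je_j]|\leq a_1a_2a_3\leq\tau\enspace.
\end{equation}

Next we compute the marginals. Define
\[ r_1(x_1)\defeq\E_{x_2,x_3}\big[\alpha_2(x_2)\alpha_3(x_3)\,\omega(x_1+x_2+x_3)\,(1-\xi(x))\big]\enspace, \]
and $r_2,r_3$ symmetrically, so that $\E[\pi\mid x_j]=(1-C_0\tau)\,\alpha_j(x_j)r_j(x_j)$. The part $1-e_1$ of $1-\xi$ contributes $(1+e_1)(1-e_1)=1-O(\tau)$ to $r_1$. The part $e_2$ contributes, in absolute value,
\[ \Big|\E_{x_2}\big[\alpha_2(x_2)e_2(x_2)\big(1+(\omega*\beta_3)(x_1+x_2)\big)\big]\Big|\leq\tau+a_1a_3\cdot a_3\leq2\tau\enspace, \]
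and the same bound holds for $e_3$. Therefore, pointwise,
\begin{equation}\label{eq:marg}
|r_j-1|=O(\tau)\enspace.
\end{equation}
None of the constants so far depends on $C_0$. We now check the four properties.
\begin{enumerate}
\item This follows from $1-\xi\leq e^{-\xi}$.
\item Both statements follow from (\ref{eq:marg}), for large $C_0$.
\item We have $\E[\pi\xi]=(1-C_0\tau)\sum_j\E[\alpha_jr_je_j]$, which is $O(\tau)$ in absolute value by (\ref{eq:triple}) and (\ref{eq:marg}). The second bound holds because $\xi^2=O(\tau)$ and $\E\pi\leq1$.
\item By symmetry let $i=1$ and $j=2$. Define the kernels
\[ K(x_1,x_2)\defeq\E_{x_3}\big[\alpha_3(x_3)\,\omega(x_1+x_2+x_3)(1-\xi(x))\big]\enspace,\qquad M(x_1,x_2)\defeq(\omega*\beta_3)(x_1+x_2)\enspace. \]
Then $|K-1-M|=O(\sqrt\tau)$ pointwise. For the rest of the proof, means and norms refer to independent $x_1\sim\alpha_1$ and $x_2\sim\alpha_2$, and kernels act as operators between these two spaces. The row means of $K$ are $r_1$ and its column means are $r_2$.

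We claim that $\|M\|_{2\to2}\leq2/127$. With respect to the uniform measures, the norm of $M$ is the largest absolute value of a Fourier coefficient of $\omega*\beta_3$, which is at most $1/127$. If $a_1,a_2\leq1$, then $\alpha_1,\alpha_2\leq2$, and changing the measures costs a factor of at most $2$. Otherwise $a_3\leq\tau$, and so $|M|\leq a_3\leq1/C_0\leq2/127$ pointwise. This proves the claim.

Also $\|M\|_{1\to\infty}\leq2$, because $0\leq\omega*\alpha_3\leq3$. By Fact~\ref{fact:rt}, $\|M\|_{4/3\to4}\leq\sqrt{4/127}<1/4$. For large $C_0$ it follows that $\|K-1\|_{4/3\to4}\leq1/3$.

Write $U=\bar U+U'$ and $V=\bar V+V'$, where $\bar U,\bar V$ are the means. Since $U,V\geq0$, we have $\|U'\|_1\leq2\bar U$ and $\|V'\|_1\leq2\bar V$. Using (\ref{eq:marg}),
\begin{align*}
\E[KUV]&=\bar U\bar V\,\E r_1+\bar V\,\E[U'r_1]+\bar U\,\E[V'r_2]+\E[(K-1)U'V']\\
&\leq(1+O(\tau))\,\bar U\bar V+\tfrac13\|U'\|_{4/3}\|V'\|_{4/3}\\
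&\leq(1+O(\tau))\,\|U\|_{4/3}\|V\|_{4/3}\enspace.
\end{align*}
The last step is the Cauchy--Schwarz inequality followed by Fact~\ref{fact:rx} with $p=4/3$. The constant in $O(\tau)$ does not depend on $C_0$, so the factor $1-C_0\tau$ in $\pi$ absorbs it.
\end{enumerate}
\end{proof}

\begin{proof}{\bf of Lemma~\ref{lem:coupling} for $k=3$.}
We generate $y$ one position at a time, by a process that may die. At position $s$, let $\alpha_j$ be the density of the next symbol under $P_j$ given $y^j_{<s}$. Note that $\alpha_j$ depends only on the prefix of player $j$. Apply Lemma~\ref{lem:cell} with $\omega=\omega_{t_s}$. Choose $(y^1_s,y^2_s,y^3_s)=x$ with probability $\pi(x)/|G|^3$, and die with the remaining probability. By Part 2 of that lemma the process is well defined, and it only reaches prefixes of positive probability under each $P_j$.

Let $\tau_s$ be the value of $\tau$ at position $s$, or $0$ if the process has died earlier. Let $\xi_s$ be the value $\xi(x)$ at position $s$, or $0$ if no $x$ is chosen there. Let $\Pi_s$ be the sub-probability distribution of the surviving prefixes of length $s$. Put $\Xi\defeq\sum_s\xi_s$, and define
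\[ \kappa(y)\defeq\Pi_N(y)\cdot\min\{1,e^{\Xi(y)}\}\enspace. \]

Multiplying Part 1 of Lemma~\ref{lem:cell} over all positions gives (a). Applying Part 2 at the positions $N,N-1,\ldots,1$ gives $\sum_y\Pi_N(y)U(y^j)\leq\E_{P_j}U$ for all $U\geq0$, and hence (b).

Next, for $i\neq j$ and all $U,V\geq0$ on $G^s$,
\begin{equation}\label{eq:hyper}
\sum_y\Pi_s(y)\,U(y^i)V(y^j)\leq\big(\E_{P_i}U^{4/3}\big)^{3/4}\big(\E_{P_j}V^{4/3}\big)^{3/4}\enspace.
\end{equation}
This is the usual tensorization of hypercontractivity, by induction on $s$. Part 4 of Lemma~\ref{lem:cell}, applied at position $s$, bounds the left side by the corresponding sum for $s-1$. In that sum $U$ is replaced by $(\E_{P_i}[U^{4/3}\mid y^i_{<s}])^{3/4}$, and $V$ likewise. This replacement leaves the right side unchanged.

By (\ref{eq:hyper}) and Jensen's inequality,
\[ \sum_y\kappa(y)\,U_i(y^i)^{3/4}U_j(y^j)^{1/2}\leq(\E_{P_i}U_i)^{3/4}\big(\E_{P_j}U_j^{2/3}\big)^{3/4}\leq(\E_{P_i}U_i)^{3/4}(\E_{P_j}U_j)^{1/2}\enspace. \]
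Summing over the pairs $i\neq j$ gives (c).

For (d), put $T\defeq\sum_s\E\tau_s$. At position $s$, the number $a_j$ is a function of $y^j_{<s}$, and $a_j\leq|G|$. Moreover $a_j\leq|G|\cdot\E|\alpha_j-1|$, so Pinsker's inequality gives $\E_{P_j}a_j^2\leq2|G|^2d_s(P_j)$. Applying (\ref{eq:hyper}) to $\Pi_{s-1}$ with $U=a_i^2$ and $V=a_j$, we get
\begin{equation}\label{eq:T}
T\leq\sum_s\sum_{i\neq j}\big(\E_{P_i}a_i^{8/3}\big)^{3/4}\big(\E_{P_j}a_j^{4/3}\big)^{3/4}=O\Big(\sum_s\sum_{i\neq j}d_s(P_i)^{3/4}d_s(P_j)^{1/2}\Big)\enspace.
\end{equation}
By Part 2 of Lemma~\ref{lem:cell}, the process dies with probability $O(T)$. By Part 3, given the past, both the absolute value of the mean of $\xi_s$ and its second moment are $O(\tau_s)$. Split $\Xi$ into the sum of these conditional means and a martingale. This gives $\E|\Xi|=O(T+\sqrt T)$. Since $1-\min\{1,e^\Xi\}\leq|\Xi|$, we obtain
\[ 1-\sum_y\kappa(y)\leq\min\{1,\,O(T+\sqrt T)\}=O(\sqrt T)\enspace. \]
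By (\ref{eq:T}) this is (d), once the constant $C$ in the definition of $\psi$ is large enough.
\end{proof}

\section{Open Questions}

\noindent{\bf Two Players}
\begin{enumerate}
\item Is there a two-player gadget of constant size that lifts randomized query complexity for all relations, even with a polynomial loss? Our method does not extend directly. Let $G=\F_2$, and let $P_1=P_2$ consist of $N$ independent bits of bias $N^{-1/2}$. Every defect is at most $1/N$, yet for $t=1^N$ the right side of (a) has total mass $(1-1/N)^N<1/e$. So Lemma~\ref{lem:coupling} fails here for every penalty that is monotone and homogeneous of degree above one. It seems that a two-player simulation must also sample variables on which the defects are tiny.
\end{enumerate}

\noindent{\bf Three or More Players}
\begin{enumerate}
\item Is $\R^k_{1/3}(f\circ g_k)=\Omega(\R_{1/3}(f))$ for some fixed $k$ and all partial functions $f$?
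\item Does quantum query complexity lift to quantum communication, with a constant-size gadget and an exponent that tends to $1$ as the number of players grows?
\end{enumerate}

\end{document}
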